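\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{mdframed}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\ep}{\varepsilon}
\newcommand{\vc}[1]{{\bf #1}}
\newcommand{\vu}{\vc{u}}
\newcommand{\vv}{\vc{v}}
\newcommand{\vk}{\vc{k}}
\newcommand{\vm}{\vc{m}}
\newcommand{\vl}{\boldsymbol{\ell}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\D}{\,{\rm d}}

\begin{document}

\title{\bf Vanishing viscosity and heat conduction do not select strong shock waves}
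\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct smooth solutions of the three--dimensional Navier--Stokes--Fourier system, with constant transport coefficients and no force or source, whose initial data converge strongly to a planar shock, but whose inviscid limit contains no shock. Instead, the two states pass through each other. The limit is a measure--valued solution that produces no entropy and is not a weak solution of the Euler system. The result holds for every sufficiently strong shock in a perfect gas with $1<\gamma<2$, in the regime of vanishing Prandtl number. It rests on a general principle: every smooth two--dimensional flow driven by a positive heat source is a limit of unforced viscous flows, at an energy cost comparable to the heat supplied.
\end{abstract}

{\small\noindent{\bf 2020 Mathematics Subject Classification:} 35Q31, 76N10 (primary); 35Q30, 35L67, 35B25 (secondary)}

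\section{Introduction}

The density $\vr$, the velocity $\vu$ and the temperature $\vt$ of a viscous, heat conducting perfect gas obey the \emph{Navier--Stokes--Fourier system}
\begin{equation}\label{NSF}
\begin{aligned}
\partial_t\vr+\Div(\vr\vu)&=0,\\
\vr(\partial_t+\vu\cdot\nabla)\vu+\nabla(\vr\vt)&=\Div\mathbb S,\\
c_v\vr(\partial_t+\vu\cdot\nabla)\vt+\vr\vt\Div\vu&=\kappa\Delta\vt+\mathbb S:\nabla\vu,
\end{aligned}
\end{equation}
where
\[
\mathbb S=\mu\Big(\nabla\vu+(\nabla\vu)^T-\tfrac23\Div\vu\,\mathbb I\Big),\qquad c_v=\frac1{\gamma-1},\quad\gamma>1 .
\]
The viscosity $\mu$ and the conductivity $\kappa$ are positive constants. The pressure is $p=\vr\vt$ and the entropy is $c_v\log\vt-\log\vr$. We work on $\T^3$, where $\T=R/2\pi Z$. For $\mu=\kappa=0$ we obtain the \emph{Euler system} of gas dynamics.

Two facts about planar shock waves form the background of this paper:
\begin{itemize}
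\item Every shock is a limit of travelling waves of \eqref{NSF} as $\mu,\kappa\to0$, see Gilbarg \cite{Gil}.
\item In two or more dimensions, Riemann data producing a shock admit infinitely many bounded entropy solutions, see Chiodaroli, De Lellis, and Kreml \cite{CDK} and Klingenberg et al.\ \cite{KKMM}.
\end{itemize}

\subsection{Selection criteria}

Feireisl, J\"ungel, and Luk\'a\v cov\'a-Medvi\v dov\'a \cite{FJL} seek to restore well posedness of the barotropic Euler system in the class of \emph{dissipative solutions}. These carry a Reynolds stress, left behind by oscillating approximations. It is shown in \cite{FJL} that the stress must vanish under a local principle of maximal dissipation. The authors point out that this puts the principle in conflict with weakly convergent approximations, and that the Euler system is ultimately meant to describe fluids of small viscosity. See \cite{Fei} for the complete system.

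Behind this program lies a basic question. \emph{Does vanishing physical dissipation itself select a solution, and does it select the shock?}

\subsection{Vanishing dissipation limits}

Physical data are never exactly planar, so the natural class consists of all limits of viscous solutions whose initial data converge in the sense of relative entropy. In one dimension, Kang and Vasseur \cite{KV} proved that weak shocks of the isentropic system are unique and stable in such a class. See also \cite{CKV,EEK}.

In several dimensions, the analogous statement is known for contact discontinuities without shear \cite{KVW,FLV}. The results for shocks require data adapted to the viscous scale, as in Gu\`es et al.\ \cite{GMWZ}. Recently, Chen, Cheng, Vasseur, and Wang \cite{CCVW} allowed large planar perturbations of a weak barotropic shock, provided the non--planar part of the data is exponentially small as the viscosity vanishes. On the other hand, Elling \cite{Ell} argued, on numerical grounds, that thin filaments may trigger alternative solutions. We are not aware of a previous proof that a shock can fail to be selected by \eqref{NSF}.

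\subsection{Interpenetrating streams}

Our main result, Theorem \ref{T1}, answers the above question in the negative. For every sufficiently strong shock we find smooth solutions of \eqref{NSF} with the following properties:
\begin{itemize}
\item The initial data converge strongly to the shock.
\item The two states interpenetrate in thin layers, and no shock appears.
\item The total entropy production tends to zero.
\item The limit has a non--zero Reynolds stress and is not a weak solution.
\end{itemize}
The limit solves a multi--stream system with a common pressure. More generally, every smooth solution of that system is an inviscid limit (Theorem \ref{T2}). Systems of this type are classical in the theory of long waves \cite{Ben,Zak}, of two--phase flow \cite{SW}, and of the Vlasov--Benney equation \cite{BB}. Our description of the layers in phase space follows \cite{Zak,Bre}.

The theorem has three restrictions. The shock is strong, the ratio $\mu/\kappa$ tends to zero, and the initial data depend on $\mu$ and $\kappa$. In particular, there is no conflict with \cite{CCVW}.

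\subsection{Removing the source}

Layers of thickness $\ep$ are Kelvin--Helmholtz unstable at the rate $1/\ep$. Hence even very accurate approximate solutions need not be close to exact ones. We first construct \emph{exact} layered flows driven by a small positive heat source. We then show that any positive heat source can be hidden in the initial data (Theorem \ref{T3}).

The heat is stored in the third velocity component of a flow independent of $x_3$. This component is passive, so it causes no instability, and it turns into heat when it is stretched. Two nested shear waves of vanishing energy stretch it at a prescribed time.

The use of a passive third component goes back to DiPerna and Majda \cite{DM}, see also Bru\`e and De Lellis \cite{BD}. The delay is produced by the mechanism of Orr \cite{Orr}. Nested waves were used to construct singularities by C\'ordoba and Mart\'inez-Zoroa \cite{CM}, and delayed transfers of energy by Tao \cite{Tao}. What is new here is their combination into a device that reproduces an arbitrary heat source.

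\bigskip
Section \ref{S2} introduces multi--stream solutions and states the results. The Riemann problem for two streams is solved in Section \ref{S3}. The layered flows are constructed in Section \ref{S4}, and the heat source is removed in Section \ref{S5}. Section \ref{S6} completes the proofs.

\section{Multi--stream solutions and inviscid limits}\label{S2}

All our solutions are independent of $x_3$. We write $\vu=(\vv,w)$ with $\vv\in R^2$, and $D=\partial_t+\vv\cdot\nabla$. Our conventions are $(\nabla\vv)_{ij}=\partial_jv_i$ and $(y_1,y_2)^\perp=(-y_2,y_1)$. For functions of $x_1$ alone we write $x$ in place of $x_1$.

\subsection{Definitions}

Given constants $\sigma_1,\dots,\sigma_J>0$, the \emph{multi--stream system} reads
\begin{equation}\label{MS}
\partial_t\vr_j+\partial_x(\vr_ju_j)=0,\qquad
\partial_tu_j+u_j\partial_xu_j=-\sigma_j\partial_xh(N)\quad\mbox{on}\ \operatorname{supp}\vr_j,
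\end{equation}
where
\[
\vr_j\ge0,\qquad N_j=\sigma_j\vr_j,\qquad N=\sum_jN_j>0,\qquad h(N)=\frac{\gamma}{\gamma-1}N^{\gamma-1}.
\]
The streams share the pressure $N^\gamma$. The $j$-th stream is isentropic and fills the volume fraction $N_j/N$. We associate to a solution the Young measure
\begin{equation}\label{YM}
\langle\V_{t,x};\Phi\rangle=\sum_j\frac{N_j}{N}\,\Phi\Big(\frac N{\sigma_j},(u_j,0),\sigma_jN^{\gamma-1}\Big),\qquad\Phi=\Phi(\vr,\vv,\vt).
\end{equation}
Lipschitz solutions of \eqref{MS} on $\T$ conserve the energy $\int(\sum_j\frac12\vr_ju_j^2+c_vN^\gamma)\D x$. They also conserve the entropy $\gamma c_v\sum_j\log\sigma_j\int\vr_j\D x$.

A sequence $(\vr_n,\vv_n,\vt_n)$ \emph{generates} $\V$ if
\[
\int_{\T^2}\varphi\,\Phi(\vr_n,\vv_n,\vt_n)(t)\to\int_{\T^2}\varphi\,\langle\V_{t,x_1};\Phi\rangle\quad\mbox{uniformly in}\ t\in[0,T]
\]
for all continuous $\varphi$ and all continuous $\Phi$ bounded by a power of $\vr+\vr^{-1}+|\vv|+\vt+\vt^{-1}$. Countably many pairs $(\varphi,\Phi)$ suffice to test this property. Therefore iterated limits can always be replaced by a diagonal sequence.

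\begin{mdframed}
\begin{Definition}[{\bf Inviscid limit}]
We call $\V$ an \emph{inviscid limit} if there are constants
\[
\mu_n\to0,\qquad\kappa_n\to0,\qquad\mu_n/\kappa_n\to0,
\]
and corresponding smooth solutions of \eqref{NSF} on $[0,T]\times\T^3$, independent of $x_3$, such that $(\vr_n,\vv_n,\vt_n)$ generates $\V$ and $\sup_t\int\vr_nw_n^2\to0$.
\end{Definition}
\end{mdframed}

\subsection{Riemann data}

Consider a left state $(\vr_L,V,\vt_L)$ moving with speed $V>0$ against a right state $(\vr_R,0,\vt_R)$ at rest. We treat two situations:
\begin{itemize}
\item{\bf [H1] Strong shock.} The states are joined by a single Lax shock, and $p_L/p_R$ exceeds a constant depending only on $\gamma$.
\item{\bf [H2] Fast collision.} The densities and temperatures are arbitrary, and $V$ exceeds a constant depending on them and on $\gamma$.
\end{itemize}
We place these states in a tube with rigid ends and extend by reflection. Thus, for $x\in(-\pi,\pi]$,
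\begin{equation}\label{data}
(\vr_0,u_0,\vt_0)=\begin{cases}(\vr_R,0,\vt_R)&\mbox{if}\ |x|<1,\\(\vr_L,\hat u(x),\vt_L)&\mbox{if}\ |x|>1,\end{cases}
\end{equation}
where $\hat u\in C^\infty(\T)$ is odd and equals $V$ near $x=-1$. Under [H1], the Euler system has a short time entropy solution with these data which consists of two shocks and is smooth elsewhere.

\subsection{Main results}

\begin{mdframed}
\begin{Theorem}[{\bf Strong shocks are not selected}]\label{T1}
Let $1<\gamma<2$ and assume {\rm[H1]} or {\rm[H2]}. There exist $T>0$ and a solution of \eqref{MS} with $J=2$, continuous for $t>0$, whose Young measure \eqref{YM} is an inviscid limit. The corresponding solutions of \eqref{NSF} have the following properties.
\begin{itemize}
\item[\rm(i)] {\bf Strong convergence of the data.} At $t=0$,
\[
(\vr_n^{\pm1},\vv_n,\vt_n^{\pm1})\to\big(\vr_0^{\pm1},(u_0,0),\vt_0^{\pm1}\big)\ \mbox{in}\ L^p\ \mbox{for all}\ p<\infty,\qquad\int\vr_nw_n^2\to0 .
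\]
In particular, the entropy relative to \eqref{data} tends to zero.
\item[\rm(ii)] {\bf No entropy production.}
\[
\int_0^T\!\!\int_{\T^3}\Big(\frac{\mathbb S_n:\nabla\vu_n}{\vt_n}+\kappa_n\frac{|\nabla\vt_n|^2}{\vt_n^2}\Big)\to0 .
\]
\item[\rm(iii)] {\bf The limit is not a weak solution.} The Reynolds stress
\begin{equation}\label{Rey}
\mathcal R=\frac{\vr_1\vr_2}{\vr_1+\vr_2}(u_1-u_2)^2
\end{equation}
is a positive constant in a wedge issuing from each jump of the data. The weak limits of the density, the momentum and the total energy do not solve the Euler system on any interval $(0,\tau)$, $0<\tau\le T$.
\end{itemize}
\end{Theorem}
\end{mdframed}

\begin{Remark}\label{R1}
Dilate space and time about the jump $x=-1$ by factors tending slowly to infinity. Under [H1] we get solutions on $R^3$ whose data converge locally to the exact planar shock, and whose limit is a self--similar two--stream solution. By \cite{Gil}, for all $\mu,\kappa>0$ there is a travelling wave joining the same states, and these waves, suitably centered, converge to the shock as $\mu,\kappa\to0$. Thus the same initial shock has two different inviscid limits along the same sequence of coefficients.
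\end{Remark}

\begin{Remark}
If the two states in [H2] have the same entropy, the limit is a dissipative solution of the isentropic system in the sense of \cite{FJL}, with periodic boundary conditions. Its total energy is constant, its Reynolds stress is $\mathcal R\,\vc e_1\otimes\vc e_1$, and its energy defect is $\frac12\int\mathcal R$. It dissipates nothing, so it is rejected by the dissipation criteria of \cite{FJL}.
\end{Remark}

Theorem \ref{T1} follows from two general results, valid for all $\gamma>1$.

\begin{mdframed}
\begin{Theorem}[{\bf Multi--stream solutions are inviscid limits}]\label{T2}
The Young measure of every smooth solution of \eqref{MS} on $[0,T]\times\T$ is an inviscid limit.
\end{Theorem}
\end{mdframed}

By a \emph{heated flow} we mean a smooth triple $(\vr,\vv,\vt)$ on $[0,T]\times\T^2$, with $\vr,\vt>0$, such that
\begin{equation}\label{HF}
D\vr+\vr\Div\vv=0,\qquad\vr D\vv+\nabla(\vr\vt)=0,\qquad q:=c_vD\vt+\vt\Div\vv>0 .
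\end{equation}

\begin{mdframed}
\begin{Theorem}[{\bf Removing a heat source}]\label{T3}
Let $(\bar\vr,\bar\vv,\bar\vt)$ be a heated flow with source $q$. For every sufficiently small $\kappa>0$ there are $\mu_n\to0$ and smooth solutions of \eqref{NSF} on $[0,T]\times\T^3$, independent of $x_3$, such that $(\vr_n,\vv_n,\vt_n)\to(\bar\vr,\bar\vv,\bar\vt)$ uniformly and
\[
\limsup_{n\to\infty}\ \sup_{t\in[0,T]}\int_{\T^2}\frac12\vr_nw_n^2\le2\int_0^T\!\!\int_{\T^2}\bar\vr q .
\]
\end{Theorem}
\end{mdframed}

\section{The Riemann problem for two streams}\label{S3}

Set $N_L=p_L^{1/\gamma}$, $N_R=p_R^{1/\gamma}$, $\sigma_1=N_L/\vr_L$, $\sigma_2=N_R/\vr_R$.

\begin{Proposition}\label{P1}
Let $1<\gamma<2$ and assume {\rm[H1]} or {\rm[H2]}. Then \eqref{MS} has a Lipschitz solution depending on $\xi=x/t$ only, which consists of three constant states separated by two simple waves. The left state is $(N_1,N_2,u_1)=(N_L,0,V)$, and the right state is $(N_1,N_2,u_2)=(0,N_R,0)$. In the middle state, $N_1,N_2>0$ and $u_1>u_2$. Each wave is a smooth function of $\xi$ on a closed interval.
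\end{Proposition}

\begin{proof}
{\bf Step 1: Simple waves.} Put $c_j^2=\sigma_jN_jh'(N)$ and $m_j=c_j^2/(u_j-\xi)^2$. The equations of a centered simple wave are
\begin{equation}\label{SW}
m_1+m_2=1,\qquad{\rm d}N_j=m_j\D N,\qquad{\rm d}u_j=-\frac{\sigma_jh'(N)}{u_j-\xi}\D N .
\end{equation}
Start from a middle state $M=(N_1^M,N_2^M,u_1^M,u_2^M)$ and set $C_j^2=\gamma\sigma_j(N_j^M)^{\gamma-1}$. Assume there is $\xi_0\in(u_2^M,u_1^M)$ such that
\begin{equation}\label{sup}
\bar m:=\frac{C_1^2}{\beta_1^2}+\frac{C_2^2}{\beta_2^2}<1,\qquad\mbox{where}\ \beta_j=|u_j^M-\xi_0| .
\end{equation}
Since $\gamma<2$, we have $c_j^2\le\gamma\sigma_jN_j^{\gamma-1}$. Suppose that
\begin{equation}\label{inv}
0<N_j\le N_j^M,\qquad u_1\ge u_1^M,\qquad u_2\le u_2^M .
\end{equation}
Then $m_1+m_2$ is a convex function of $\xi\in(u_2,u_1)$, infinite at the end points and at most $\bar m$ at $\xi_0$. It equals $1$ at two simple roots $\xi_-<\xi_0<\xi_+$.

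Solve \eqref{SW} with $\xi=\xi_+$ and $N$ decreasing from $N^M$. The $N_j$ decrease, $u_1$ increases and $u_2$ decreases, so \eqref{inv} persists. As $\xi_+-u_2\ge\beta_2$, we get $m_2\le\bar m$ and
\begin{equation}\label{est}
\log\frac{N_2^M}{N_2}\le\sigma_2\frac{h(N^M)-h(N)}{\beta_2^2},\qquad
u_2^M-u_2\le\sigma_2\frac{h(N^M)-h(N)}{\beta_2},\qquad
N^M-N\le\frac{N_1^M}{1-\bar m}.
\end{equation}
Thus $N_2$ stays away from zero, whereas $N_1$ reaches zero because $m_1\ge1-\bar m$. The velocity $u_1$ stays bounded, since $u_1-\xi\ge c_1$ and $\int N_1^{-1/2}\D N<\infty$.

Differentiating $m_1+m_2=1$ along the wave gives
\[
\Big(3\sum_j\frac{m_j^2}{N_j}+\frac{\gamma-2}N\Big)\D N+2\sum_j\frac{m_j}{u_j-\xi}\D\xi=0 .
\]
The first coefficient is at least $(\gamma+1)/N$ by the Cauchy--Schwarz inequality. The second is $\partial_\xi(m_1+m_2)$, which is positive at $\xi_+$. Hence $\xi$ increases as $N$ decreases, and we have a centered wave. With $b=u_1-\xi$ and $m_1=1-m_2$,
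\[
\frac{{\rm d}N}{{\rm d}\xi}=-2b\,\frac{m_1-b\,m_2/(\xi-u_2)}{3m_1\sigma_1h'(N)+b^2\big(3m_2^2/N_2+(\gamma-2)/N\big)} .
\]
So $(N,N_2,u_1,u_2)$ solves a system of ordinary differential equations in $\xi$ that is smooth near $b=0$, where ${\rm d}b/{\rm d}\xi=-1/3$. The wave is therefore smooth up to its end point $b=N_1=0$, and its end state depends continuously on $M$.

The root $\xi_-$ gives in the same way a wave on the left, which ends where $N_2=0$. It satisfies \eqref{est} with the indices exchanged and $u_1-u_1^M$ in place of $u_2^M-u_2$.

\medskip\noindent{\bf Step 2: Matching.} Let $\mathcal F$ map $(\log N_1^M,\log N_2^M,u_1^M,u_2^M)$ to the same four quantities, where those of stream $1$ are evaluated in the left end state and those of stream $2$ in the right one. We need to attain the point $(\log N_L,\log N_R,V,0)$. By Brouwer's theorem, it is enough that $\mathcal F$ be uniformly close to the identity on a ball of fixed radius about this point.

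Under [H2], take $\beta_1=\beta_2$. Then \eqref{sup} holds for large $V$, and \eqref{est} gives $\mathcal F-{\rm id}=O(1/V)$.

Under [H1], scale so that $\vr_L=p_L=1$ and let $p_R\to0$. The Rankine--Hugoniot relations give
\[
\vr_R\to\frac{\gamma-1}{\gamma+1},\qquad V^2\to\frac2{\gamma-1}>\gamma,\qquad N_R\to0,\qquad\sigma_2\to0 .
\]
On a small fixed ball, $C_1^2$ is close to $\gamma$ and $C_2\to0$. Hence \eqref{sup} holds uniformly, with a small fixed $\beta_2$. By \eqref{est}, $\log N_2$ and $u_2$ change by $O(\sigma_2)$ across the right wave. Across the left wave $N$ changes by $O(N_R)$, and so do $\log N_1$ and $u_1$. Again $\mathcal F-{\rm id}\to0$.
\end{proof}

\section{Layered flows}\label{S4}

\begin{Proposition}\label{P2}
The Young measure of a smooth solution of \eqref{MS} on $[0,T]\times\T$ is generated by a sequence of heated flows.
\end{Proposition}

\begin{proof}
{\bf Step 1: Phase space.} Let $\psi\in\T$ and $u^0(\psi)=R\cos(J\psi)$, with $R$ fixed below. Given smooth functions $\sigma(t,x,\psi)\ge0$, $\Omega(t,x,\psi)$, $E(t,x)$ and a positive measure $n_0$ on $\T^2$, consider
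\begin{equation}\label{char}
\dot x=u,\qquad\dot\psi=\Omega,\qquad\dot u=\sigma\,(E+c(t)),\qquad u|_{t=0}=u^0(\psi),\qquad
c=-\frac{\int\sigma E\D n}{\int\sigma\D n}.
\end{equation}
Here $n(t)$ is the image of $n_0$ under the map $(x,\psi)(0)\mapsto(x,\psi)(t)$. For every $m$, this is an ordinary differential equation for the map and its velocity in $C^m(\T^2)$. Its solution depends continuously on $\sigma,\Omega,E$ in the $C^\infty$ topology and on $n_0$ in the weak topology, as long as $\int\sigma\D n>0$. If the map is a diffeomorphism, we regard $u$ as a function of $(t,x,\psi)$ and write $D=\partial_t+u\partial_x+\Omega\partial_\psi$. Let $\mathcal N(t,x)$ be the density of the $x$-marginal of $\sigma n$.

We start with the following choice. Let $E=-\partial_xh(N)$, so that $\partial_xN^\gamma=-NE$. Take
\[
R_0>\max_j\|u_j\|_\infty,\qquad C_0=\max_j\sigma_j\|E\|_\infty,\qquad R>R_0+C_0T+1 .
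\]
Let $\chi$ be smooth and non--increasing, with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. On the intervals $\pm I_j$, where $I_j=[(j-1)\pi/J,j\pi/J]$, put
\[
\sigma=\sigma_j\,\chi(|u^0|-R_0-C_0t),\qquad\Omega=\sigma E/\partial_\psi u^0 .
\]
Both functions are smooth, as $\sigma$ vanishes near the critical points of $u^0$. Define $\psi_j(x)\in I_j$ by $u^0(\psi_j(x))=u_j(0,x)$, and let
\[
n_0=\frac12\sum_j\vr_j(0,x)\D x\otimes\big(\delta_{\psi_j(x)}+\delta_{-\psi_j(x)}\big).
\]
Then \eqref{char} is solved by $u=u^0(\psi)$ and $c=0$. The map is the flow of the vector field $(u^0,\Omega)$, so it is a diffeomorphism. The curves carrying $n$ move with the streams, and $\mathcal N=N$. Moreover $D\sigma\ge0$, by the choice of $C_0$.

\medskip\noindent{\bf Step 2: Regularization.} Fix $\delta>0$. We make four modifications, each much smaller than the preceding ones.
\begin{itemize}
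\item[(a)] Add a positive constant to $\sigma$.
\item[(b)] Replace $\sigma,\Omega,E$ by partial sums of their Fourier series in $(x,\psi)$.
\item[(c)] Mollify $n_0$ in $\psi$ by an even kernel with small support.
\item[(d)] Add a positive constant to $n_0$, and replace it by a partial sum of its Fourier series.
\end{itemize}
The map remains a diffeomorphism, and $u$ and $c$ change little. Also $\mathcal N$ changes little in $C^1([0,T]\times\T)$. In (a)--(c) this holds because the carrying curves and their small translates remain graphs over $x$, and in (d) because $n_0$ is already smooth. Modification (a) preserves $D\sigma\ge0$, since $\partial_x\sigma=0$ and $\Omega$ is unchanged. Consequently, after (b)--(d), $D\log\sigma$ is bounded below by an arbitrarily small negative number.

The choice of $c$ gives $\int(E+c)\mathcal N\D x=0$. We may therefore define $P(t,x)$ by
\[
\partial_xP=-(E+c)\mathcal N,\qquad\int_\T P\D x=\int_\T\big(N^\gamma+\delta e^{C_1t}\big)\D x .
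\]
Then $P$ is as close as we wish to $N^\gamma+\delta e^{C_1t}$ in $C^1$. Choose $C_1>\gamma(R+2)\|\nabla_{t,x}\log N\|_\infty$, so that $D\log(1+\delta e^{C_1t}N^{-\gamma})>0$. For $\bar l=\log(\sigma/\mathcal N)$ we obtain
\begin{equation}\label{ent}
D(\log P+\gamma\bar l)=\gamma D\log\sigma+D\log(P/\mathcal N^\gamma)>0 .
\end{equation}

Replace $\psi$ by the coordinate
\[
Y=\frac{2\pi}{\mathcal N}\int_0^\psi\sigma n\D\psi'\in\T,
\]
and put $U=DY$, $\bar u=u$. Then $e^{-\bar l}\D Y=2\pi n\D\psi$. In the variables $(t,x,Y)$ we have $D=\partial_t+\bar u\partial_x+U\partial_Y$ and
\begin{equation}\label{hyd}
D\bar l=\partial_x\bar u+\partial_YU,\qquad D\bar u=-e^{\bar l}\partial_xP .
\end{equation}
All these functions are smooth in $t$ and real analytic in $(x,Y)$, uniformly on $[0,T]$. The functions $\bar l,\bar u$ are even in $Y$, and $U$ is odd.

\medskip\noindent{\bf Step 3: The transverse momentum equation.} We keep $U$ and $P$ fixed and solve
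\begin{equation}\label{CK}
Dl=\partial_xu+\partial_YU,\qquad Du=-e^l\partial_xp,\qquad p=P-\ep^2\partial_Y^{-1}(e^{-l}DU),
\end{equation}
where now $D=\partial_t+u\partial_x+U\partial_Y$. The initial data are those of $(\bar l,\bar u)$. The solution is sought even in $Y$, so $e^{-l}DU$ is odd and has a periodic primitive. We take the one with zero mean.

We use analytic norms as in \cite{LO},
\[
\|f\|_s=\|\Lambda^se^{\nu(t)\Lambda}f\|_{L^2},\qquad\Lambda=(1-\Delta_{x,Y})^{1/2},
\]
where $0<\nu\le\nu_0$ and $\nu_0$ is smaller than the radius of analyticity in Step 2. These are algebra norms for $s>1$. The symbol $\lambda(k)=\langle k\rangle^3e^{\nu\langle k\rangle}$ satisfies
\[
|\lambda(k)-\lambda(k')|\le C\big(\langle k'\rangle^{-1}+\nu\big)\lambda(k')\langle k-k'\rangle^4e^{\nu|k-k'|}.
\]
Commuting and integrating by parts, we deduce
\[
\big|\big((\bar u\partial_x+U\partial_Y)f,f\big)_3\big|\le C\|f\|_3^2+C\nu\|f\|_{7/2}^2 .
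\]

Let $Z=(\eta(l-\bar l),u-\bar u)$, where $\eta\in(0,1)$, and suppose $\|Z\|_3\le1$. Besides the above transport term, the equation for $Z$ contains three terms with derivatives:
\begin{itemize}
\item the term $\eta\,\partial_x(u-\bar u)$ in the first component;
\item the quadratic term $(u-\bar u)\partial_xZ$;
\item the term $\ep^2e^l\partial_x\partial_Y^{-1}(e^{-l}DU)$, whose $\|\cdot\|_{5/2}$ norm is at most $C_\eta\ep^2(1+\|Z\|_{7/2})$, since $DU$ contains no derivative of $u$.
\end{itemize}
The remaining terms are bounded by $C_\eta\|Z\|_3$ in $\|\cdot\|_3$. Hence
\[
\frac12\frac{\rm d}{{\rm d}t}\|Z\|_3^2\le\big(\dot\nu+C\nu+\eta+C_\eta\|Z\|_3+C_\eta\ep^2\big)\|Z\|_{7/2}^2+C_\eta\big(\|Z\|_3^2+\ep^2\big),
\]
with $C$ independent of $\eta$. Take $\nu=\nu_0e^{-(C+1)t}$ and $\eta<\nu(T)/2$. For small $\ep$, Gronwall's lemma and a continuity argument give $\|Z\|_3=O(\ep)$ on $[0,T]$. The same estimate holds for the Fourier--Galerkin approximations, which preserve parity. This yields a smooth solution of \eqref{CK}, and $(l,u,p)\to(\bar l,\bar u,P)$ in $C^1([0,T]\times\T^2)$ as $\ep\to0$.

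\medskip\noindent{\bf Step 4: The flows.} For $1/\ep$ a large integer, put
\[
x_1=x,\qquad x_2=\ep Y,\qquad\vr=e^{-l},\qquad\vv=(u,\ep U),\qquad\vt=pe^l .
\]
Then \eqref{CK} gives the first two equations in \eqref{HF}. By \eqref{ent}, $q=c_v\vt D(\log p+\gamma l)>0$. So this is a heated flow.

As $\ep\to0$, $\Phi(\vr,\vv,\vt)$ converges weakly to the density of the $x$-marginal of
\[
\frac\sigma{\mathcal N}\,\Phi\Big(\frac{\mathcal N}\sigma,(\bar u,0),\frac{P\sigma}{\mathcal N}\Big)\,n .
\]
Undo the modifications in the order (d), (c), (b), (a), and then let $\delta\to0$. During the first three limits, $\sigma$ is bounded below. During the last two, $n$ is carried by curves on which $\sigma\ge\min_j\sigma_j$. Thus in each limit $\Phi$ is evaluated on a fixed compact set, and the result is \eqref{YM}, uniformly in $t$. A diagonal sequence generates $\V$.
\end{proof}

\section{Removing the heat source}\label{S5}

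In this section $\kappa>0$ is fixed, and all constants may depend on it. We write $r=\log\vr$.

\subsection{Systems with internal variables}

A \emph{law} is a pair of smooth functions $(Q,G)$. It defines the following system on $\T^2$, in which $z$ takes values in an open subset of a Euclidean space:
\begin{equation}\label{IV}
\begin{aligned}
Dr+\Div\vv&=0,& D\vv+\vt\nabla r+\nabla\vt&=0,\\
c_vD\vt+\vt\Div\vv&=\kappa e^{-r}\Delta\vt+Q(r,z),\qquad& Dz&=G(r,z,\nabla\vv).
\end{aligned}
\end{equation}
For solutions of \eqref{NSF} independent of $x_3$, we have $Dw=\mu e^{-r}\Delta w$. Set $z=\sqrt\mu\,\nabla w$, $d=\Div\vv$, $\omega=\curl\vv$. Then \eqref{NSF} takes the form \eqref{IV} with $Q=e^{-r}|z|^2$ and $G=-(\nabla\vv)^Tz$, and with the terms
\begin{equation}\label{visc}
\vc f=\mu e^{-r}\big(\tfrac43\nabla d+\nabla^\perp\omega\big),\qquad\mu e^{-r}B(\nabla\vv),\qquad\mu\nabla(e^{-r}\Div z)
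\end{equation}
added to the right--hand sides of the equations for $\vv,\vt,z$, respectively. Here $B$ is a quadratic form. We refer to this as the \emph{viscous case}, and put $\mu=0$ otherwise.

In both cases, $(r,\vv)$ solves a symmetrizable hyperbolic or hyperbolic--parabolic system, and $\vt$ solves a parabolic equation, which gains the derivative lost in $z$. The standard energy method \cite{Kaw,Maj} therefore gives local solutions with $(r,\vv,\vt)\in H^s$ and $z\in H^{s-1}$, for $s\ge4$. They remain smooth as long as the state stays in a compact set and $\nabla r,\nabla\vv,\nabla\vt,\nabla^2\vt,\sqrt\mu\nabla^2\vv,\sqrt\mu\nabla z$ stay bounded. Indeed, the Moser and commutator inequalities give
\begin{equation}\label{tame}
\|(r,\vv,\vt)(t)\|_{H^s}+\|z(t)\|_{H^{s-1}}\le C\big(1+\|(r,\vv,\vt)(0)\|_{H^s}+\|z(0)\|_{H^{s-1}}\big),
\end{equation}
with $C$ depending on those bounds but not on $\mu\le1$.

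\subsection{Stability of oscillating approximations}

\begin{Lemma}\label{L1}
Consider \eqref{IV} with a fixed law, or the viscous case with $\mu\le\ep^2$. Let $\tilde U=(\tilde r,\tilde\vv,\tilde\vt,\tilde z)$ be a family of smooth functions on $[0,T]\times\T^2$, depending on $\ep$, that satisfy the equations up to $O(\ep^{40})$ in $C^6(\T^2)$. Suppose that $\tilde U$ ranges in a fixed compact set of states, $\|\tilde U\|_{C^6}\le C\ep^{-6}$, and
\begin{equation}\label{bd}
\|\tilde r\|_{C^2}+\|\tilde\vt\|_{C^2}+\|\tilde\vv\|_{C^1}+\|\Div\tilde\vv\|_{C^1}+\sqrt\mu\,\|\tilde\vv\|_{C^2}+\sqrt\mu\,\|\tilde z\|_{C^1}\le C .
\end{equation}
In the viscous case suppose also $\tilde z=\sqrt\mu\nabla\tilde w$. Then, for small $\ep$, the solution $U$ with the data $\tilde U(0)$ exists on $[0,T]$, and $\sup_t\|U-\tilde U\|_{C^2}\to0$.
\end{Lemma}

\begin{proof}
We work on the maximal interval where $\|U-\tilde U\|_{C^2}$ is below a small fixed constant. There $U$ obeys \eqref{bd}, and \eqref{tame} gives $\|U\|_{H^5}\le C\ep^{-6}$.

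\medskip\noindent{\bf Step 1: Comparison along trajectories.} Let $X,\tilde X$ be the flows of $\vv,\tilde\vv$. Put $\Psi=\tilde X_t\circ X_t^{-1}$ and $\mathbb M=\nabla\Psi-\mathbb I$. The maps $\Psi^{\pm1}$ are uniformly Lipschitz. For any quantity $f$ write $[f]=f-\tilde f\circ\Psi$, so that $D[f]=[Df]$. With $\vc g=\nabla r$ and $\vc h=\nabla\vt$, define
\[
\mathcal Y=\ep^{40}+\big\|\big([r],[\vt],[\vc g],[\vc h],[d],[\omega],[z],\mathbb M\big)\big\|_{L^2}.
\]
The symbol $O(\mathcal Y)$ denotes a term whose $L^2$ norm is at most $C\mathcal Y$. The chain rule gives
\begin{equation}\label{R1a}
[\partial_if]=\partial_i[f]+\|\nabla\tilde f\|_\infty O(\mathcal Y).
\end{equation}
Hence $\Div[\vv]$ and $\curl[\vv]$ are $O(\mathcal Y)$, and so are $\nabla[\vv]$, $[\nabla\vv]$ and $D\mathbb M$. Likewise $\curl[\vc h]$ and $\sqrt\mu\curl[z]$ are $O(\mathcal Y)$.

Let $\mathcal J=\det\nabla\Psi$. Both $D\log\mathcal J$ and $D[r]$ equal $-[d]$, the latter up to the residual. Hence $\nabla\log\mathcal J=\nabla[r]+O(\ep^{40})=O(\mathcal Y)$. Piola's identity
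\[
(\partial_i\tilde f)\circ\Psi=\mathcal J^{-1}\partial_j\big(({\rm cof}\,\nabla\Psi)_{ij}\,\tilde f\circ\Psi\big)
\]
then yields a version of \eqref{R1a} that needs no bound on $\nabla\tilde f$:
\begin{equation}\label{R2a}
[\partial_if]=\partial_i[f]+\|\tilde f\|_\infty\big(\Div O(\mathcal Y)+O(\mathcal Y)\big).
\end{equation}

\medskip\noindent{\bf Step 2: Energy estimate.} Let dots stand for smooth functions of $r,\vt,\vc g,\vc h,\nabla\vv,z$. Their differences $[\,\cdots]$ are $O(\mathcal Y)$. The equations and their derivatives read
\begin{align*}
Dr&=\cdots,& c_vD\vt&=\kappa e^{-r}\Div\vc h+\cdots,\\
D\vc g&=-\nabla d+\cdots,& Dd&=-\vt\Div\vc g-\Div\vc h+\Div\vc f+\cdots,\\
D\omega&=\curl\vc f+\cdots,& c_vD\vc h&=\nabla(\kappa e^{-r}\Div\vc h+\cdots)+\cdots,\\
Dz&=\mu\nabla(e^{-r}\Div z)+\cdots.
\end{align*}
Take differences. For the outer derivatives in $\Div\vc f$, $\curl\vc f$ and in the equations for $\vc h$ and $z$, use \eqref{R2a}. For all other derivatives use \eqref{R1a}. By \eqref{bd}, the errors are of three types:
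\begin{itemize}
\item $O(\mathcal Y)$ in all equations;
\item $\Div O(\mathcal Y)$ in the equation for $\vc h$;
\item $\sqrt\mu\Div O(\mathcal Y)$ in the equations for $d,\omega,z$.
\end{itemize}
Multiply the equations for $\vc g$ and $d$ by $\frac43\vt[\vc g]$ and $\frac43[d]$. Multiply each of the others, including the one for $\mathbb M$, by its own unknown. The terms with $\nabla[d]$ and $\Div[\vc g]$ cancel after integration by parts, up to $C\mathcal Y^2$. Using the orthogonality of $\nabla[d]$ and $\nabla^\perp[\omega]$ and the bounds on the curls, we see that the dissipative terms control
\[
\|\nabla[\vc h]\|_{L^2}^2+\mu\|\nabla([d],[\omega],[z])\|_{L^2}^2
\]
up to $C\mathcal Y^2$. This absorbs the errors and the terms with $\Div[\vc h]$. By Gronwall's lemma $\mathcal Y\le C\ep^{40}$, and the time integral of the last display is at most $C\ep^{80}$.

\medskip\noindent{\bf Step 3: Conclusion.} We have $D[\vv]=[\vc f]+O(\mathcal Y)$ and $D(\Psi-{\rm id})=-[\vv]$. Hence $[\vv]$ and $\Psi-{\rm id}$ are $O(\ep^{40})$ in $L^2$, and $\|U-\tilde U\|_{L^2}\le C\ep^{34}$. Interpolation with the $H^5$ bound gives $\|U-\tilde U\|_{H^4}\le C\ep^2$. As $H^4\subset C^2$, the maximal interval is $[0,T]$.
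\end{proof}

\subsection{Two--scale limits}

Let $\zeta\in\T$ be a fast variable. We denote the mean in $\zeta$ by $\langle\cdot\rangle$ and the $\zeta$-derivative by a prime. For $\vk\ne0$ put
\[
\Pi(\vk)=\frac{\vk^\perp\otimes\vk}{|\vk|^2},\qquad\mbox{so that}\quad\Pi(\vk)^T\vc y=\frac{\vk^\perp\cdot\vc y}{|\vk|^2}\,\vk .
\]
Consider a smooth \emph{profile} $\Gamma(\zeta)$ with $\langle\Gamma\rangle=0$, and a smooth \emph{phase} $\phi:\T^2\to\T$ with $\nabla\phi\ne0$. The \emph{average} of \eqref{IV} is the system in which $z=z(t,x,\zeta)$, the source $Q$ is replaced by $\langle Q\rangle$, and the last equation is replaced by
\begin{equation}\label{avg}
Dz=G\big(r,z,\nabla\vv+\vr\,\Gamma(\zeta)\,\Pi(\vk)\big),\qquad D\vk=-(\nabla\vv)^T\vk,\qquad\vk(0)=\nabla\phi .
\end{equation}
It describes a shear wave of vanishing amplitude but finite gradient. The local theory above applies to it, with $\zeta$ as a parameter.

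The stored energy $f^2$, with wave vector $\vl$, will be described by the law
\begin{equation}\tag{L1}
z=(f,\vl),\qquad Df=-\frac{|\vl|^2}\vr f,\qquad D\vl=-(\nabla\vv)^T\vl,\qquad Q=\frac{2|\vl|^2}\vr f^2 .
\end{equation}

\begin{Lemma}\label{L2}
Let $1/\ep$ run through the large integers.
\begin{itemize}
\item[\rm(a)] Let $(r,\vv,\vt,z,\vk)$ be a smooth solution of the average of \eqref{IV} on $[0,T]$. Then \eqref{IV} has smooth solutions on $[0,T]$ with $z^\ep(0,x)=z(0,x,\phi(x)/\ep)$.
\item[\rm(b)] Let $(r,\vv,\vt,f,\vl)$ be a smooth solution of \eqref{IV}, {\rm(L1)} on $[0,T]$, with $\vl(0)=\lambda\vc e_1$ and $0<\lambda\le1$. Then \eqref{NSF} with $\mu=\lambda^2\ep^2$ has smooth solutions on $[0,T]$, independent of $x_3$, with $w^\ep(0,x)=2f(0,x)\sin(x_1/\ep)$.
\end{itemize}
In both cases $(r^\ep,\vv^\ep,\vt^\ep)\to(r,\vv,\vt)$ uniformly.
\end{Lemma}

\begin{proof}
We construct approximate solutions of arbitrary order, as in \cite{Gue}. Put $\lambda=0$ in case (a), and $\phi=x_1$ in case (b). Use the ansatz
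\[
r=\bar r+\ep^2r^*,\qquad\vt=\bar\vt+\ep^2\vt^*,\qquad\vv=\bar\vv+\ep\alpha\vk^\perp+\ep^2\beta\vk,\qquad\vk=\nabla\Theta .
\]
The barred quantities and $\Theta$ depend on $(t,x)$. The functions $\alpha,\beta,r^*,\vt^*$ depend also on $\zeta$ and have zero mean. The last unknown is $z(t,x,\zeta)$ in case (a) and $w(t,x,\zeta)$ in case (b). All unknowns are formal power series in $\ep$, to be evaluated at $\zeta=\Theta/\ep$. We require
\[
\bar D\Theta=0,\qquad\Theta(0)=\phi,\qquad\mbox{where}\ \bar D=\partial_t+\bar\vv\cdot\nabla .
\]
Since $\vk^\perp\cdot\vk=0$, we have $D=\bar D+O(\ep)$ and $\nabla\vv=\nabla\bar\vv+\alpha'\vk^\perp\otimes\vk+O(\ep)$.

Insert the ansatz and separate the means in the equations for $r,\vv,\vt$. Divide the mean--free parts of the first two by $\ep$, and split the second into its components along $\vk^\perp$ and $\vk$. Modulo power series in $\ep$ without constant term, we obtain two groups of equations.

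The first group consists of $\bar D\Theta=0$, the first three equations of \eqref{IV} for $(\bar r,\bar\vv,\bar\vt)$ with the source $\langle Q\rangle$, and
\begin{gather*}
\bar D\Big(\frac{|\vk|^2\alpha}{\bar\vr}\Big)=\frac{\lambda^2|\vk|^4}{\bar\vr^2}\alpha'',\\
\mbox{(a)}\quad\bar Dz=G\big(\bar r,z,\nabla\bar\vv+\alpha'\vk^\perp\otimes\vk\big),\qquad\quad
\mbox{(b)}\quad\bar Dw=\frac{\lambda^2|\vk|^2}{\bar\vr}w'' .
\end{gather*}
Here $Q=\lambda^2|\vk|^2(w')^2/\bar\vr$ in case (b). To derive the equation for $\alpha$ we used $\bar D\vk^\perp=(\nabla\bar\vv-\Div\bar\vv\,\mathbb I)\vk^\perp$. The second group is
\begin{align*}
|\vk|^2\beta'&=-\Div(\alpha\vk^\perp)-\alpha\vk^\perp\cdot\nabla\bar r,\\
\kappa|\vk|^2(\vt^*)''&=\bar\vr\big(\langle Q\rangle-Q\big),\\
|\vk|^2(\bar\vt r^*+\vt^*)'&=-\vk\cdot\big(\bar D(\alpha\vk^\perp)+\alpha\nabla\bar\vv\,\vk^\perp\big).
\end{align*}
The first group does not involve $\beta,r^*,\vt^*$. At order zero it is solved by the given solution. In case (a) we take $\alpha'=\vr\Gamma/|\vk|^2$. In case (b) we take $\alpha=0$, $\lambda\vk=\vl$ and $w=2f\sin\zeta$.

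At each higher order we must solve the linearization of the first group, with a known smooth right--hand side and zero initial data. The corrections to $(\bar r,\bar\vv,\bar\vt)$ solve a symmetrizable hyperbolic--parabolic system. The other corrections enter it only through the heat source, which is needed in $L^2(0,T;H^{s-1})$ for an estimate in $H^s$. The corrections to $\vk$, $\alpha$, and $z$ or $w$ solve, in this order, linear equations along the trajectories, with diffusion in $\zeta$ if $\lambda>0$. Their sources contain at most one $x$-derivative of the corrections to $(\bar r,\bar\vv,\bar\vt)$. The estimates thus close in $H^s$ for the latter and in $H^{s-1}_xH^m_\zeta$ for the former, for all $s,m$. Picard iteration gives a smooth solution on $[0,T]$.

At every order, the second group then determines $\beta,\vt^*,r^*$ by integration in $\zeta$, because its right--hand sides have zero mean.

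Truncate the series at a sufficiently high order, keeping $\vk=\nabla\Theta$. The form of the ansatz implies \eqref{bd}. Lemma \ref{L1} completes the proof.
\end{proof}

\subsection{Releasing heat at a prescribed time}

For a large parameter $A$, consider the law obtained from (L1) by adding a shear wave with wave vector $\vm\ne0$:
\begin{equation}\tag{L2}
\begin{gathered}
z=(f,\vl,\vm),\qquad Df=-\frac{|\vl|^2}\vr f,\qquad Q=\frac{2|\vl|^2}\vr f^2,\\
D\vl=-\big(\nabla\vv+A\vr\,\Pi(\vm)\big)^T\vl,\qquad D\vm=-(\nabla\vv)^T\vm .
\end{gathered}
\end{equation}
Fix an arc $I\subset\T$, not dense in $\T$, and a smooth $\Gamma$ with $\langle\Gamma\rangle=0$ and $\Gamma=1$ on $I$.

\begin{Lemma}\label{L3}
Let $(\bar r,\bar\vv,\bar\vt)$ be a smooth solution of the first three equations in \eqref{IV}, with $Q$ replaced by a smooth function $\bar q(t,x)>0$. There are smooth functions $s(\zeta)$ and $f_0(x,\zeta)$ with
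\[
\langle s\rangle=0,\qquad\int_{\T^2}\bar\vr(0)\langle f_0^2\rangle\le2\int_0^T\!\!\int_{\T^2}\bar\vr\bar q,
\]
such that the following holds. Take the average of \eqref{IV}, {\rm(L2)} with profile $A\Gamma$ and phase $x_1$, and with the initial data
\[
(r,\vv,\vt)=(\bar r,\bar\vv,\bar\vt)(0),\qquad f=f_0,\qquad\vl=A^{-1/2}\vc e_1,\qquad\vm=\vc e_2+As(\zeta)\vc e_1 .
\]
For large $A$ it has a smooth solution on $[0,T]$, and $(r,\vv,\vt)\to(\bar r,\bar\vv,\bar\vt)$ uniformly as $A\to\infty$.
\end{Lemma}

\begin{proof}
{\bf Step 1: The internal variables.} Let $X(t,a)$ be the flow of $\vv$, and put $F=\nabla_aX$ and $\vk_i=F^{-T}\vc e_i$. In this proof $\vr_0=\bar\vr(0,a)$, so that $\vk_1^\perp\cdot\vk_2=1/\det F=\vr/\vr_0$. The wave vector in \eqref{avg} is $\vk_1$. Introduce the clock
\[
S(t,a)=\int_0^t\frac{\vr^2}{\vr_0|\vk_1|^2}\D t' .
\]
For $\zeta\in I$, direct substitution shows that along the trajectories
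\begin{equation}\label{Orr}
\vm=\vk_2-A(S-s)\vk_1,\qquad\vl=A^{-1/2}(\vk_1+b\,\vm),\qquad b=\int_0^t\frac{A\vr^2}{\vr_0|\vm|^2}\D t' .
\end{equation}
Moreover,
\[
Q=f_0^2\,\mathcal K,\qquad\mathcal K=H\exp\Big(-\int_0^tH\D t'\Big),\qquad H=\frac2{A\vr}\,|\vk_1+b\,\vm|^2 .
\]
The vector $\vm$ is short only when $S$ is close to $s$. At that moment $b$ jumps from nearly zero to a value of order one, and the release of heat begins.

\medskip\noindent{\bf Step 2: The data.} Bars refer to the given flow. Extend $\bar F$ and $\bar q\circ\bar X$ smoothly to $0\le t\le T+1$, keeping $\det\bar F$ and $\bar q$ positive. Let $\chi(t)$ be smooth, equal to $1$ on $[0,T]$, and supported in $t<T+\frac12$. Define $g(a,s)$ for $s\ge0$ by
\begin{equation}\label{g}
g(a,\bar S(t,a))\,\partial_t\bar S(t,a)=\chi(t)^2\,\bar q(t,\bar X(t,a)),
\end{equation}
and by zero for larger $s$. Then $\sqrt g$ is smooth. Choose $s(\zeta)$ with zero mean so that on $I$ it increases from $0$ to $\max_a\bar S(T+1,a)$, with $\sqrt{s'}\in C_c^\infty(I)$. Put
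\[
f_0^2=2\pi\,s'(\zeta)\,g(a,s(\zeta))\ \mbox{on}\ I,\qquad f_0=0\ \mbox{elsewhere}.
\]
Then $\langle f_0^2\rangle=\int\chi^2\,\bar q\circ\bar X\D t$. This gives the required bound if $\chi$ falls off quickly enough. The heat source of the averaged system is $\langle Q\rangle=\int_0^\infty g(a,s)\,\mathcal K\D s$.

\medskip\noindent{\bf Step 3: Bounds uniform in $A$.} Fix $t\le T$. The source at $(t,a)$ depends only on the path $F(\cdot,a)$ on $[0,t]$. Suppose $|F-\bar F|<\delta_0$ there, with $\delta_0$ small, and extend $F-\bar F$ as a constant to later times. Substituting $s=S(t_0)$, we get
\begin{equation}\label{QA}
\langle Q\rangle=\mathcal Q_A(t,a,F-\bar F):=\int_0^{T+1}g(a,S(t_0))\,\dot S(t_0)\,\mathcal K(t,t_0)\D t_0 .
\end{equation}
For fixed $t_0$, the kernel $\mathcal K$ extends holomorphically to complex continuous paths $F$ with $|F-\bar F|<\delta_0$, and to complex $\vr_0$ with $|\vr_0-\bar\vr(0,a)|<\delta_0$. To see this, replace each $|\vc y|^2$ by $\vc y\cdot\vc y$ and put $\tau=A(t-t_0)$. We have
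\[
S(t)-S(t_0)=\big(\bar S(t)-\bar S(t_0)\big)(1+O(\delta_0)),\qquad|\bar\vm|\asymp1+|\tau| .
\]
It follows that $\vm\cdot\vm=|\bar\vm|^2(1+O(\delta_0))$ and $b=\bar b\,(1+O(\delta_0))$, where
\[
\bar b\asymp\int_{-At_0}^\tau\frac{{\rm d}\tau'}{1+\tau'^2}.
\]
For $\tau\le1$ we have $|b|\le C/(1+|\tau|)$, so $\vk_1+b\vm$ is bounded. For $\tau\ge1$ we have $\bar b\asymp1$ and
\[
\vk_1+b\vm=-bA\big(S(t)-S(t_0)\big)\vk_1+O(1).
\]
Consequently $|H|\le CA^{-1}(1+\tau_+^2)$ and $\operatorname{Re}H\ge A^{-1}(c\tau_+^2-C)$, with $c>0$. Therefore
\begin{equation}\label{ker}
|\mathcal K(t,t_0)|\le C\big(A^{-1}+A(t-t_0)_+^2\big)\exp\big(-cA(t-t_0)_+^3\big).
\end{equation}
The integral of the right--hand side in $t_0$ is bounded independently of $A$. By Cauchy's estimates, \eqref{ker} also holds for all Fr\'echet derivatives of $\mathcal K$ in $(F,\vr_0)$, on a smaller ball. The factor $g(a,S(t_0))\dot S(t_0)$ is smooth and does not contain $A$. We conclude that every derivative of $\mathcal Q_A$ with respect to $a$ and to the path, in the supremum norm, is bounded \emph{uniformly in $A$ and $t$}.

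\medskip\noindent{\bf Step 4: The limit $A\to\infty$.} Take $F=\bar F$ and $t>0$, and put $t_0=t-A^{-1/3}y$. By \eqref{ker}, the range $y<0$ contributes $O(1/A)$ to \eqref{QA}. For $y>0$,
\[
b\to\frac{\vr^2}{\vr_0}\int_{-\infty}^\infty\frac{{\rm d}\tau}{|\vk_2-\tau\dot S\,\vk_1|^2}>0,
\]
with all coefficients evaluated at $(t,a)$. Hence $A^{-1/3}H\to3\beta y^2$ and $\int_0^tH\to\beta y^3$ for some $\beta=\beta(t,a)>0$. Since $\int_0^\infty3\beta y^2e^{-\beta y^3}\D y=1$, dominated convergence and \eqref{g} give
\[
\mathcal Q_A(t,a,0)\to\bar q(t,\bar X(t,a)).
\]
By Step 3 the functions $\mathcal Q_A(t,\cdot,0)$ are bounded in $C^4$. Therefore
\[
e_A(t):=\|\mathcal Q_A(t,\cdot,0)-\bar q\circ\bar X\|_{H^3}\to0\quad\mbox{in}\ L^2(0,T).
\]

\medskip\noindent{\bf Step 5: Existence on $[0,T]$.} Let $Z(t)=\|(r-\bar r,\vv-\bar\vv,\vt-\bar\vt)\|_{H^4}$ for the local solution of the averaged system. As long as $Z$ is below a small constant independent of $A$, the equation for the flow gives
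\[
\int_0^t\|\partial_t(X-\bar X)\|_{H^4}\D t'\le C\int_0^tZ\D t' .
\]
This bounds the $L^2$ norm in $a$ of $\sup_{t'\le t}|\partial_a^\alpha(F-\bar F)|$ for $|\alpha|\le3$. By Step 3 and the chain rule, in Eulerian variables,
\[
\|\langle Q\rangle-\bar q\|_{H^3}\le C\int_0^tZ\D t'+Ce_A(t).
\]
The usual $H^4$ estimate for the difference, in which conduction absorbs one derivative of the source, now yields
\[
Z(t)^2\le C\int_0^t\big(Z^2+\|\langle Q\rangle-\bar q\|_{H^3}^2\big)\D t'\le C\int_0^t\big(Z^2+e_A^2\big)\D t' .
\]
All constants are independent of $A$. Thus $Z\to0$ uniformly on the interval of existence. For fixed $A$, the variables $\vk_1,\vm,\vl,f$ solve successively linear equations along the trajectories. They stay bounded, and $\vk_1,\vm$ stay away from zero. So the solution continues smoothly to $t=T$.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

For small $\kappa$, the function $\bar q=q-\kappa\Delta\bar\vt/\bar\vr$ is positive, and $\int\bar\vr\bar q=\int\bar\vr q$. We make four successive approximations. Each is uniform in $(r,\vv,\vt)$ and arbitrarily accurate.

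\begin{enumerate}
\item Lemma \ref{L3} approximates the heated flow by a solution of the average of (L2), for some large $A$.

\item Lemma \ref{L2}(a) approximates this by a solution of (L2) itself. Its data are $f=f_0(x,x_1/\ep_1)$, $\vl=A^{-1/2}\vc e_1$, and $\vm=\nabla\phi$, where
\[
\phi=x_2+\ep_1A\int_0^{x_1/\ep_1}s(\zeta)\D\zeta .
\]
As $\langle s\rangle=0$, this is a phase on $\T^2$.

\item Choose $\chi\in C_c^\infty(I)$ with $\langle\chi^2\rangle=1$. The solution just found gives a solution of the average of (L1), with profile $A\Gamma$, phase $\phi$, and $\vk=\vm$. Indeed, replace $f$ by $\chi(\zeta)f$ and keep $\vl$ for $\zeta\in I$. For the other $\zeta$, solve the linear equation for $\vl$ with the same initial value. By Lemma \ref{L2}(a), this is approximated by a solution of (L1) with $\vl(0)=A^{-1/2}\vc e_1$.

\item Lemma \ref{L2}(b) approximates the latter by solutions of \eqref{NSF} with arbitrarily small $\mu$.
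\end{enumerate}

In steps 2--4, the initial value of $\int\vr f^2$, and finally of $\int\frac12\vr w^2$, stays arbitrarily close to $\int\bar\vr(0)\langle f_0^2\rangle$. Since $\int\vr w^2$ is non--increasing in time, the theorem follows. \qed

\section{Proofs of the main results}\label{S6}

\subsection{Proof of Theorem \ref{T2}}

By Proposition \ref{P2}, $\V$ is generated by heated flows. For each of them, $\int_0^T\!\int\vr q$ is the increase of the total energy on $[0,T]$. The multi--stream solution conserves energy, so this quantity tends to zero. Apply Theorem \ref{T3} to the $n$-th flow with some $\kappa_n\le1/n$. Then choose $\mu_n\le\kappa_n/n$ so small that the approximation is sufficiently accurate. \qed

\subsection{Proof of Theorem \ref{T1}}

Place the solution of Proposition \ref{P1} at $x=-1$ and its mirror image at $x=1$. On the remaining part of the arc $|x|>1$, use the classical isentropic solution with the data \eqref{data}, as stream $1$. For small $T$ these pieces are separated by constant states. They form a solution of \eqref{MS} on $[0,T]\times\T$, with Young measure $\V$.

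This solution is a limit of smooth ones. In each simple wave, replace $\xi$ by a solution of
\[
\partial_t\Xi+\Xi\,\partial_x\Xi=0
\]
with smooth non--decreasing data, which pass from the smallest to the largest speed of that wave on an interval of length $\delta$. Put the two intervals on either side of the jump. The waves then never overlap, since $\xi_-<\xi_+$. Each wave is smooth up to its end points, so we obtain smooth solutions of \eqref{MS}. They are uniformly bounded, with $N$ bounded below, and they converge in $C([0,T];L^1)$ as $\delta\to0$. By Theorem \ref{T2} and a diagonal argument, $\V$ is an inviscid limit.

At $t=0$, $\V$ is the Dirac mass at \eqref{data}, which gives (i). The integral in (ii) equals the increase of $\int\vr_n(c_v\log\vt_n-\log\vr_n)$ on $[0,T]$. It tends to zero because the limit conserves entropy.

Finally, $\mathcal R$ is a positive constant in the middle state and vanishes outside the waves. The weak limits of the density, the first component of the momentum, and the energy are
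\[
\vr=\vr_1+\vr_2,\qquad m=\vr_1u_1+\vr_2u_2,\qquad\mathcal E=\frac{m^2}{2\vr}+\frac{\mathcal R}2+c_vN^\gamma .
\]
By \eqref{MS},
\[
\partial_tm+\partial_x\Big(\frac{m^2}\vr+\mathcal R+N^\gamma\Big)=0 .
\]
The Euler momentum flux of $(\vr,m,\mathcal E)$ is $m^2/\vr+\frac{\gamma-1}2\mathcal R+N^\gamma$. A weak solution would therefore satisfy $(3-\gamma)\partial_x\mathcal R=0$, which is false at every $t>0$. This proves (iii). \qed

\section{Conclusion}

For a strong planar shock, the class of vanishing dissipation limits with strongly convergent data contains both the shock and a shock--free measure--valued solution (Remark \ref{R1}). Hence this class does not provide a selection criterion for the multi--dimensional Euler system. It is not contained in the set of weak solutions, and its elements need not produce any entropy. The Reynolds stress in the definition of dissipative solutions is thus realized by the physical equations, with no forcing, from the simplest discontinuous data.

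Our argument uses supersonic relative motion of the two streams. It also uses heat conduction that is strong compared with viscosity, to smooth the released heat. It does not decide whether the same phenomenon occurs for weak shocks, at a fixed Prandtl number, or for data converging to a smooth function.

\end{document}
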